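\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\oH}{\overline{H}}
\newcommand{\hh}{\tfrac12}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

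\title{KPZ Exponents for Hamilton--Jacobi Equations on the Real Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the KPZ exponents for the growth equation $\partial_t h=\frac12\partial_x^2h+H(\partial_xh)+\xi$ on the real line at fixed coupling. The noise is Gaussian, white in time and smooth in space, and $H$ is a general Lipschitz and strictly convex Hamiltonian, such as $\sqrt{1+u^2}$. For almost every slope of the initial condition the height fluctuations are of exact order $t^{1/3}$, the characteristics wander on the scale $t^{2/3}$, and the interface is diffusive up to that scale. As a consequence the solution is tight under the $1{-}2{-}3$ scaling, with non-degenerate limit points. The proof uses neither a Cole-Hopf transform nor a formula for the invariant measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

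In this work we determine the size of the fluctuations of the interface $h\colon\RR_{\ge0}\times\RR\to\RR$ which solves
\begin{equation}\label{eqn:hj}
\partial_th=\hh\partial_x^2h+H(\partial_xh)+\xi,\qquad h(0,x)=\theta x.
\end{equation}
Here $\xi$ is a Gaussian noise with covariance $\delta(t-s)R(x-y)$ for a smooth and compactly supported $R$, and the Hamiltonian $H$ is Lipschitz and strictly convex (see Assumption~\ref{assu:main}). The example to keep in mind is a positive multiple of $H(u)=\sqrt{1+u^2}$, which describes growth in the normal direction. No parameter is assumed to be small.

This example is where Kardar, Parisi and Zhang \cite{KPZ86} started from: they arrived at their equation by replacing the square root with its second order Taylor polynomial. According to the \emph{strong KPZ universality conjecture} the replacement is invisible on large scales. As long as the effective growth velocity is a curved function of the slope, the height should fluctuate on the scale $t^{1/3}$ and decorrelate over distances $t^{2/3}$. Bakhtin and Khanin \cite{BK18} proposed Hamilton--Jacobi equations with general convex $H$ as the natural setting for this conjecture.

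The \emph{weak} form of the conjecture, in which the coupling is sent to zero, is by now well understood. Hairer and Quastel \cite{HQ18}, and then Hairer and Xu \cite{HX19}, showed that in this regime equations of the type \eqref{eqn:hj} converge to the KPZ equation on the torus. On the real line the limiting equation was solved pathwise by Perkowski and Rosati \cite{PR19} with the help of the Cole-Hopf transform, and by Zhang, Zhu and Zhu \cite{ZZZ22} without it, and Yang \cite{Yan25} derived it from a class of nonlinear SPDEs. These results concern the time scale on which the nonlinearity first becomes visible.

At fixed coupling the known proofs of the exponents depend on exact information about the model. For the KPZ equation they were found in \cite{BQS11,ACQ11}, and convergence to the KPZ fixed point of \cite{MQR21} was shown in \cite{QS23,Vir20}. Coupling arguments \cite{CG06,BS10,BKS12} reach beyond integrable models, for example to the interacting diffusions of Landon, Noack and Sosoe \cite{LNS23}, but they need explicit product invariant measures. Equation \eqref{eqn:hj} has no such structure. It is not linearised by the Cole-Hopf transform, it is not Galilean invariant, and its invariant measures are not explicit (see \cite{DDG+23} for the qualitative theory). For related models with a general nonlinearity the variance bounds we know of in the literature are of order $t/\log t$ \cite{MN12,Cha23}, and the recent work \cite{GL26} describes KPZ behaviour for general stochastic conservation laws as wide open.

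Here we prove the exponents, with matching upper and lower bounds. Let $\oH(\theta)=\lim_t\EE h(t,0)/t$ be the effective Hamiltonian. Our main result, Theorem~\ref{thm:main}, states that for Lebesgue-almost every $\theta$, all large $t$ and all $|x|\ge2$
\[
\Var h(t,0)\asymp t^{2/3},\qquad t\oH(\theta)-\EE h(t,0)\asymp t^{1/3},\qquad \Var\big(h(t,x)-h(t,0)\big)\asymp |x|\wedge t^{2/3},
\]
where $\asymp$ means equality up to constant factors. The last relation is the scaling law of Family and Vicsek \cite{FV85}. The role of the directed polymer is played by the \emph{characteristic}
\[
dX_s=H'\big(\partial_xh(t-s,X_s)\big)\,ds+dB_s,\qquad X_0=0,
\]
which is the generalised polymer of \cite{BK18} and the analogue of the optimally controlled diffusion of \cite{GP17,PR19}. We show that $\EE|X_t-\oH'(\theta)t|\asymp t^{2/3}$. The upper bounds hold for all moments, and the one for the height extends to random initial conditions with diffusive increments.

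The proof has three ingredients. The first is a Gaussian integration by parts formula, in which two characteristics stop contributing once they have met. The formula and this cancellation were discovered by Gu and Quastel \cite{GQ24} for the KPZ equation, through its Feynman-Kac representation. Gu, Quastel and Xian \cite{GQX26} used them to express the variance of the flat KPZ fixed point through coalescence probabilities. We observe that the formula is a consequence of translation invariance alone, so that it holds for every $H$, and that for Lipschitz $H$ its kernel obeys deterministic bounds. This gives the roughness exponent $1/2$ with no knowledge of the invariant measure. The second ingredient is a closed system of inequalities between height fluctuations, wandering and the error $t\oH-\EE h$. It is in the spirit of \cite{CG06,BS10}, with convexity in place of exact formulas. The third is a lower bound on the curvature of $\oH$. Here we shear the noise, as in \cite{BCK14,BD23}. Since $H''$ degenerates at infinity, we also have to show that characteristics do not see large slopes too often, and this requires a multiscale argument.

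\subsection{Structure}
Section~\ref{sec:prelim} collects the basic properties of the equation and of its characteristics. In Section~\ref{sec:ibp} we prove the integration by parts formula (Proposition~\ref{prop:ibp}) and deduce that the interface is diffusive. Section~\ref{sec:exponents} contains the curvature bound (Proposition~\ref{prop:curvature}), the upper bounds (Proposition~\ref{prop:upper}) and the lower bounds. It ends with Theorem~\ref{thm:main} and with tightness under the $1{-}2{-}3$ scaling (Corollary~\ref{cor:tight}). The multiscale estimate is postponed to Section~\ref{sec:paths}, which does not depend on Section~\ref{sec:exponents}. Two auxiliary lemmata are proven in the appendices.

\begin{remark}
We do not prove the full universality conjecture. We expect that the limit points in Corollary~\ref{cor:tight} are the flat KPZ fixed point, up to scaling, but we do not identify them. Moreover, our theorem needs the slope to be \emph{typical} (Definition~\ref{def:typical}). This holds for almost every $\theta$, but we cannot check it for a prescribed one such as $\theta=0$. We conjecture that $\oH'$ is locally Lipschitz, in which case every slope is typical. Finally, the Lipschitz bound on $H$ is used throughout, so polynomial Hamiltonians are not covered.
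\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{The Equation}
Let $W$ be a space-time white noise and let $\xi=\varphi*W$, with convolution in space. The following is in force everywhere.

\begin{assumption}\label{assu:main}
The Hamiltonian $H$ belongs to $C^2(\RR)$, and there are $L,c_0>0$ and $m\in\NN$ such that
\[
|H'(u)|\le L,\qquad H''(u)\ge c_0(1+|u|)^{-m},\qquad u\in\RR.
\]
The function $\varphi\in C_c^\infty(\RR)$ is even, non-increasing on $[0,\infty)$ and not identically zero.
\end{assumption}

The covariance $R=\varphi*\varphi$ is even and supported in some interval $[-r,r]$. It is non-increasing on $[0,\infty)$, because $\varphi$ is a mixture of indicators of symmetric intervals, and $R(y)<R(0)$ for $y\neq0$ by Cauchy--Schwarz. Implicit constants may depend on $H$, on $\varphi$ and on the order of the moment under consideration, but never on time. In Sections~\ref{sec:prelim} and~\ref{sec:ibp} they do not depend on the initial condition.

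We call $f\in C^1(\RR)$ \emph{admissible} if $f'$ grows at most exponentially. For such $f$ and $|\lambda|\le1$ we write $h^{f,\lambda}$ for the solution to
\begin{equation}\label{eqn:mild}
h(t)=P_tf+\Xi(t)+\int_0^tP_{t-s}\big[H(\partial_xh(s))+\lambda\partial_xh(s)\big]ds,\qquad \Xi(t)=\int_0^tP_{t-s}\,\xi(ds),
\end{equation}
where $P_t$ is the semigroup of $\hh\partial_x^2$, and we set $u^{f,\lambda}=\partial_xh^{f,\lambda}$. We drop $\lambda$ when it vanishes, and we write $\theta$ in place of $f$ when $f(x)=\theta x$.

The Gaussian field $\Xi$ is continuous in time and smooth in space, and $H$ is globally Lipschitz. Hence a Picard iteration in the norm $\sup_{s\le t}\sup_xe^{-k|x|}(|h|+|\partial_xh|)$, with $k$ large, gives a unique global solution. This norm of the solution has moments of all orders, and the solution depends continuously on $\lambda$, on $\Xi$ and on translations of $f$. By interior Schauder estimates $h-\Xi$ is of class $C^{1,2}$ for $t>0$.

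For $z\in\RR$ the field $\widetilde W(s,y)=W(s,y+z+\lambda s)$ is again a white noise. Indicating the noise in square brackets, uniqueness gives
\begin{equation}\label{eqn:shear}
h^f(s,x+z+\lambda s)[W]=h^{f(\cdot+z),\lambda}(s,x)[\widetilde W].
\end{equation}
In particular $h^\theta(t,x)-\theta x$ is stationary in $x$. We write
\[
a_\theta(t)=\EE h^\theta(t,0),\qquad Y^\theta_t(x)=h^\theta(t,x)-\theta x-a_\theta(t).
\]

\subsection{Characteristics}
Let $B$ be a Brownian motion independent of $W$. We use $\bP,\bE$ for averages over Brownian motions with $W$ fixed, and $\PP,\EE,\|\cdot\|_p$ for averages over all the randomness. The \emph{characteristic} of $h^f$ from $(t,x)$ is the solution $X=X^f$ to
\[
X_s=x+\int_0^sH'\big(u^f(t-s',X_{s'})\big)ds'+B_s,\qquad s\in[0,t].
\]
The drift is bounded by $L$ and locally Lipschitz in space for $s<t$, so $X$ is well defined. Note that $X-B$ is $L$-Lipschitz.

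Let $u=u^f$, $\tilde u=u^{g,\lambda}$ and $\Delta=h^{g,\lambda}-h^f$. The noise cancels in the equation for $\Delta$:
\[
\partial_t\Delta=\hh\partial_x^2\Delta+H'(u)\partial_x\Delta+\Psi(\tilde u,u)+\lambda\tilde u,\qquad \Psi(\tilde u,u)=H(\tilde u)-H(u)-H'(u)(\tilde u-u).
\]
By It\^o's formula along $X=X^f$,
\begin{equation}\label{eqn:ito}
\Delta(t,x)=(g-f)(X_t)+\int_0^t\big(\Psi(\tilde u,u)+\lambda\tilde u\big)(t-s,X_s)\,ds-\int_0^t(\tilde u-u)(t-s,X_s)\,dB_s.
\end{equation}
With $G(\tilde u,u)=c_0^{-1}(1+|u|+|\tilde u|)^m$, Assumption~\ref{assu:main} yields
\begin{equation}\label{eqn:bregman}
\Psi(\tilde u,u)\ge\frac{(\tilde u-u)^2}{2G(\tilde u,u)},\qquad\text{and hence}\qquad\Psi(\tilde u,u)+\lambda\tilde u\ge\lambda u-\frac{\lambda^2}2G(\tilde u,u).
\end{equation}
We can also absorb $\Psi$ into the drift. If $\widehat X$ is the diffusion from $(t,x)$ with the \emph{secant drift} $\int_0^1H'(u+\rho(\tilde u-u))d\rho$, which is again bounded by $L$, then
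\begin{equation}\label{eqn:secant}
\Delta(t,x)=\bE\Big[(g-f)(\widehat X_t)+\lambda\int_0^t\tilde u(t-s,\widehat X_s)\,ds\Big].
\end{equation}

\begin{lemma}[Comparison]\label{lem:comparison}
Let $f,g$ be admissible.
\begin{enumerate}
\item If $f\le g+c$ for a constant $c$, then $h^f\le h^g+c$.
\item If $f'\le g'$, then $u^f\le u^g$, and $X^f\le X^g$ when both start from the same point and are driven by the same Brownian motion.
\item We have $h^g(t,x)\ge h^f(t,x)+\bE(g-f)(X^f_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eqn:secant}. For fixed $B$ the point $\widehat X_t$ is non-decreasing in $x$. So if $g-f$ is non-decreasing, then so is $\Delta(t,\cdot)$. Since $H'$ is increasing, the drifts of the two characteristics are then ordered, and thus also the paths. The last claim is \eqref{eqn:ito} with $\Psi\ge0$.
\end{proof}

We denote by $D$ the Malliavin derivative with respect to $W$, and by $\mathbb D^{1,p}$ the associated Sobolev spaces \cite{Nua06}.

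\begin{lemma}\label{lem:malliavin}
For all $p$ we have $h^f(t,x)\in\mathbb D^{1,p}$, with $D_{s,y}h^f(t,x)=\one_{s\le t}\,\bE\,\varphi(X_{t-s}-y)$. Moreover
\[
\|h^{f,\lambda}(t,x)-\EE h^{f,\lambda}(t,x)\|_p\lesssim\sqrt t.
\]
\end{lemma}

\begin{proof}
Replace $W$ by $W+\ve k$ with $k\in C_c^\infty$. As in \eqref{eqn:secant}, the solution changes by $\ve\bE\int_0^t(\varphi*k)(t-s,\widehat X_s)ds$ for a secant diffusion $\widehat X$. This is at most $|\ve|\sqrt{tR(0)}\|k\|_{L^2}$ in absolute value, for every $\lambda$, and the bound extends to $k\in L^2$ by continuity. A functional that is Lipschitz along Cameron--Martin directions lies in $\mathbb D^{1,p}$ and has Gaussian concentration \cite[Sections 4.5 and 5.11]{Bog98}. For $\lambda=0$ and $\ve\to0$ the secant drift converges locally uniformly to $H'(u^f)$. So $\widehat X\to X$, which identifies the derivative.
\end{proof}

\subsection{Diffusive Processes}
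We call a continuous process $Y$ on $\RR$ \emph{diffusive} if for every $p$ there is $C_p$ with $\|Y(x)-Y(y)\|_p\le C_p|x-y|^{1/2}$ for all $x,y$. For $\delta>0$ and a base point $y_0$ we define
\[
M_\delta=\sup_{y\in\RR}\big(|Y(y)-Y(y_0)|-\delta|y-y_0|\big)\ge0.
\]

\begin{lemma}\label{lem:chaining}
If $Y$ is diffusive, then $\|M_\delta\|_p\lesssim\delta^{-1}$. For $A\ge1$, the positive part of the same supremum over $|y-y_0|\ge A\delta^{-2}$ has $L^p$ norm $\lesssim A^{-1/2}\delta^{-1}$. The constants depend only on the family $(C_p)$.
\end{lemma}

\begin{proof}
By Kolmogorov's criterion and scaling, $S(\ell)=\sup_{|y-y_0|\le\ell}|Y(y)-Y(y_0)|$ satisfies $\|S(\ell)\|_p\lesssim\sqrt\ell$. The region $\ell\le|y-y_0|\le2\ell$ contributes at most $(S(2\ell)-\delta\ell)^+\le S(2\ell)^3/(\delta\ell)^2$, whose norm is $\lesssim\delta^{-2}\ell^{-1/2}$. Summing over $\ell=2^kA\delta^{-2}$ gives the second claim. For the first we take $A=1$ and add $S(\delta^{-2})$.
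\end{proof}

\section{Integration by Parts}\label{sec:ibp}

\subsection{An Informal Calculation}
This subsection only serves as motivation. The slope $u=u^\theta$ solves
\[
\partial_tu=\hh\partial_x^2u+H'(u)\partial_xu+\partial_x\xi,
\]
so that formally $u(t,x)-\theta=\bE\int_0^t\partial_x\xi(t-s,X_s)ds$. We integrate by parts in the noise and use Lemma~\ref{lem:malliavin}. The term in which the derivative falls on the law of $X$ pairs a symmetric Hessian with the odd function $R'$, and so it vanishes. We are left with
\[
\operatorname{Cov}\big(u(t,x),h(t,x')\big)=\EE\int_0^tR'(X_s-X'_s)\,ds,
\]
for two characteristics from $x$ and $x'$. After their first meeting they are exchangeable and contribute nothing. Before it, they spend a time of order one within distance $r$. So the covariance is comparable to the probability that they meet.

Consequently $\Var h(t,0)$ is comparable to the length $\ell$ on which characteristics coalesce, and on this length the mean slope fluctuates by $\ell^{-1/2}$. If $\oH''$ is of order one, such a change of slope displaces a characteristic by $t\ell^{-1/2}$. Equating this with $\ell$ gives $\ell=t^{2/3}$.

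\subsection{The Covariance Kernel}
Fix $t>0$ and a deterministic admissible $f$, and write $h=h^f$ and $u=u^f$. We need two versions of the formula, one from translating the noise and one from shearing it. They correspond to the following choices of a weight $\omega$ and of a field $\bar u$, where $X$ starts from $(t,x)$:
\begin{align}
\omega(s)&=1, & \bar u(t,x)&=\bE f'(X_t),\label{eqn:case1}\\
\omega(s)&=s/t, & \bar u(t,x)&=\frac1t\,\bE\int_0^tu(t-s,X_s)\,ds.\label{eqn:case2}
\end{align}
Let $X,X'$ be characteristics from $(t,x)$ and $(t,x')$, driven by independent Brownian motions. Let $\tau$ be the first time at which they meet, with $\tau=\infty$ if there is none, and define the antisymmetric kernel
\[
K(x,x')=\bE\int_0^t\omega(t-s)R'(X_s-X'_s)\,ds.
\]

\begin{proposition}\label{prop:ibp}
In both cases, for every polynomial $\Phi$ evaluated at $(h(t,x_1),\dots,h(t,x_n))$,
\[
\EE\big[(u(t,x)-\bar u(t,x))\,\Phi\big]=\sum_{i=1}^n\EE\big[K(x,x_i)\,\partial_i\Phi\big].
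\]
\end{proposition}

\begin{proof}
Write $\omega(s)=\alpha+\beta s$. For small $z$ set $F_z=h^{f(\cdot+\alpha z),\beta z}(t,x)$ and $W^z(s,y)=W(s,y+z\omega(s))$. Since $\omega(t)=1$, Equation \eqref{eqn:shear} reads $h(t,x+z)=F_z[W^z]$. Therefore
\[
\frac{h(t,x+z)-h(t,x)}z=\frac{F_z-F_0}z[W^z]+\frac{F_0[W^z]-F_0}z.
\]
As $z\to0$ the left-hand side tends to $u(t,x)$ in $L^2$. By \eqref{eqn:secant}, $(F_z-F_0)/z\to\bar u(t,x)$ almost surely and with bounded moments. Composition with $W^z$ is a strongly continuous group of isometries of $L^2(\PP)$, so also the first term on the right tends to $\bar u(t,x)$ in $L^2$.

We test the second term against $\Phi$ and apply Lemma~\ref{lem:rotation} to the group $U_zk(s,y)=k(s,y-z\omega(s))$ on $L^2([0,t]\times\RR)$. Its generator is $A=-\omega\partial_y$. By Lemma~\ref{lem:malliavin} we have $ADF_0=\omega(s)\bE\varphi'(X_{t-s}-y)$, which is bounded in $L^2([0,t]\times\RR)$. Since $\int\varphi'(X-y)\varphi(X'-y)dy=R'(X-X')$, we find $\langle ADF_0,Dh(t,x_i)\rangle=K(x,x_i)$. The claim follows from the chain rule.
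\end{proof}

\begin{lemma}\label{lem:kernel}
Let $x<x'$. In both cases, and almost surely,
\begin{equation}\label{eqn:K-upper}
0\le K(x,x')\lesssim(x'-x)\wedge\bP(X'_t-X_t<r).
\end{equation}
If $\omega=1$ and $x'-x\ge1$, then also $K(x,x')\gtrsim\bP(\tau\le t)$.
\end{lemma}

\begin{proof}
Set $Z=X'-X$. After time $\tau$ the two paths solve the same equation from the same point, with independent Brownian motions. By the strong Markov property under $\bP$, the law of $Z$ after $\tau$ is thus symmetric. Since $R'$ is odd,
\[
K(x,x')=\bE\int_0^{\tau\wedge t}\omega(t-s)\,(-R')(Z_s)\,ds,
\]
and the integrand is non-negative. We have $dZ=b_sds+\sqrt2\,dw$ with $|b_s|\le2L$ and a Brownian motion $w$.

Let $\gamma=2L+1$ and $\chi(z)=e^{\gamma(r-z)^+}-1-\gamma(r-z)^+$. This function is $C^1$ and piecewise $C^2$, it vanishes on $[r,\infty)$, and $\chi''-2L|\chi'|\ge1$ on $(0,r)$. It\^o's formula gives
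\[
K(x,x')\lesssim\bE\int_0^{\tau\wedge t}\one_{Z_s<r}\,ds\le\bE\chi(Z_{\tau\wedge t})-\chi(x'-x).
\]
The right-hand side is at most $\chi(0)-\chi(x'-x)\lesssim x'-x$. It is also at most $\chi(0)\bP(Z_{\tau\wedge t}<r)$. By the symmetry after $\tau$ the last probability is at most $2\bP(Z_t<r)$, which proves \eqref{eqn:K-upper}.

For the lower bound choose a compact interval $I\subset(0,1)$ of positive length on which $-R'>0$. Let $\tilde\chi\colon\RR\to[0,1]$ be smooth, equal to $1$ on the left of $I$ and to $0$ on its right. Since $\tilde\chi(x'-x)=0$,
\[
\bP(\tau\le t)\le\bE\tilde\chi(Z_{\tau\wedge t})\lesssim\bE\int_0^{\tau\wedge t}\one_I(Z_s)\,ds\lesssim K(x,x').\qedhere
\]
\end{proof}

\subsection{Roughness}
A bounded kernel gives moment bounds, by an argument that is familiar from Stein's method (cf.\ \cite{NV09}).

\begin{proposition}\label{prop:roughness}
In both cases \eqref{eqn:case1} and \eqref{eqn:case2}, for all $\theta\in\RR$, $\ell>0$ and even $p$,
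\begin{align*}
\|h(t,x+\ell)-h(t,x)-\theta\ell\|_p&\le\ell\sup_{z\in[x,x+\ell]}\|\bar u(t,z)-\theta\|_p+C_p(\ell\wedge\sqrt\ell),\\
\|u(t,x)-\theta\|_p&\le\sup_{z\in[x,x+1]}\|\bar u(t,z)-\theta\|_p+C_p.
\end{align*}
In particular $Y_t^\theta$ is diffusive and $\|u^\theta(t,x)-\theta\|_p\lesssim1$, uniformly in $t$ and $\theta$.
\end{proposition}

\begin{proof}
Let $Q=h(t,x+\ell)-h(t,x)-\theta\ell=\int_x^{x+\ell}(u(t,z)-\theta)dz$. Proposition~\ref{prop:ibp} with $\Phi=Q^{p-1}$ gives
\[
\EE Q^p=\int_x^{x+\ell}\EE\Big[(\bar u(t,z)-\theta)Q^{p-1}+(p-1)\big(K(z,x+\ell)+K(x,z)\big)Q^{p-2}\Big]dz.
\]
By \eqref{eqn:K-upper} and H\"older's inequality, $\|Q\|_p^2\le\|Q\|_p\,\ell\sup_z\|\bar u(t,z)-\theta\|_p+Cp(\ell\wedge\ell^2)$. This implies the first bound. For the second we divide by $\ell$, let $\ell\to0$ and use Fatou's lemma. If $f(x)=\theta x$, then $\bar u=\theta$ in the case \eqref{eqn:case1}.
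\end{proof}

For the rest of this section we take $f(x)=\theta x$ and $\omega=1$. The next identities are the analogues of those in \cite{GQX26}.

\begin{lemma}\label{lem:variance}
Let $k(y)=\EE K(0,y)$. Then
\begin{equation}\label{eqn:variance}
\Var h^\theta(t,0)=\int_0^\infty k(y)\,dy,\qquad\Var\big(h^\theta(t,x)-h^\theta(t,0)\big)=2\int_0^{|x|}k(y)\,dy.
\end{equation}
If $X$ is the characteristic from $(t,0)$, then for every $y_0\in\RR$ and even $p$
\begin{equation}\label{eqn:height-by-wandering}
\Var h^\theta(t,0)\lesssim1+\EE|X_t-y_0|,\qquad\|Y^\theta_t(0)\|_p^2\lesssim1+\|X_t-y_0\|_p.
\end{equation}
\end{lemma}

\begin{proof}
The second identity in \eqref{eqn:variance} is the display in the previous proof for $p=2$, combined with stationarity. Write $Y=Y^\theta_t$. By Proposition~\ref{prop:ibp},
\[
\EE\big[(Y(0)-Y(x))Y(0)^{p-1}\big]=(p-1)\,\EE\Big[Y(0)^{p-2}\int_0^xK(0,y)dy\Big].
\]
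Spatial translations of white noise are mixing, so $\EE[Y(x)Y(0)^{p-1}]\to0$ as $x\to\infty$. With $\Gamma=\int_0^\infty K(0,y)dy$ we obtain $\EE Y(0)^p=(p-1)\EE[Y(0)^{p-2}\Gamma]$. For $p=2$ this is the first identity, and in general it gives $\|Y(0)\|_p^2\le(p-1)\|\Gamma\|_{p/2}$.

Let $X'$ start from $y>r$. If $X_t'-X_t<r$, then one of $|X_t-y_0|$ and $|X_t'-y-y_0|$ exceeds $(y-r)/2$. These two variables have the same law under $\PP$. So \eqref{eqn:K-upper} implies
\begin{equation}\label{eqn:K-tail}
\|K(0,y)\|_{p/2}\lesssim\PP\big(|X_t-y_0|>(y-r)/2\big)^{2/p},\qquad y>r.
\end{equation}
Integrating over $y$ gives the first bound in \eqref{eqn:height-by-wandering}. For the second we first bound the right-hand side of \eqref{eqn:K-tail} by $1\wedge(2\|X_t-y_0\|_p/(y-r))^2$.
\end{proof}

Finally, characteristics do meet in the long run. From the equation for $Z$ we see that two characteristics at distance at most $d$ meet within one unit of time with $\bP$-probability at least
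\[
\pi(d):=\bP(\sqrt2\,B_1\le-d-2L)>0.
\]

\begin{lemma}\label{lem:coalescence}
As $t\to\infty$ we have $\PP(\tau\le t)\to1$, uniformly over $x'-x$ in bounded sets.
\end{lemma}

\begin{proof}
Let $d=x'-x>0$ and $q=\PP(\tau>t)>0$. By stationarity $\EE Z_s=d$ for all $s\le t$. By the symmetry after $\tau$, also $\EE[Z_s\one_{\tau>s}]=d$. Markov's inequality gives $\PP(\tau>s,\,Z_s\le2d/q)\ge q/2$. Hence $\PP(s<\tau\le s+1)\ge q\,\pi(2d/q)/2$ for $s\le t-1$. Summing over integer $s$ we find $\lfloor t\rfloor\,q\,\pi(2d/q)\le2$, which forces $q\to0$.
\end{proof}

\section{The KPZ Exponents}\label{sec:exponents}

In this section all characteristics start from $(t,0)$ and are driven by the same Brownian motion, unless we say otherwise. By Lemma~\ref{lem:comparison}, $X^\theta$ is non-decreasing in $\theta$. We will use the following estimate, which is proven in Section~\ref{sec:paths}.

\begin{proposition}\label{prop:paths}
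Let $\gamma$ be a random path, which may depend on both $W$ and $B$, such that $\gamma_0$ is deterministic and $\gamma-B$ is $(L+1)$-Lipschitz. Then for all $p\ge1$ and $t>0$
\[
\EE\int_0^t|u^\theta(t-s,\gamma_s)|^p\,ds\lesssim t,
\]
with a constant that is independent of $\gamma$ and locally uniform in $\theta$.
\end{proposition}

\subsection{The Effective Hamiltonian}
Restarting the equation at time $T$ gives
\begin{equation}\label{eqn:restart}
a_\theta(T+t)-a_\theta(T)=\EE h^f(t,0),\qquad f(y)=\theta y+Y(y),
\end{equation}
where $Y$ is a copy of $Y_T^\theta$ that is independent of $W$. Since $Y$ is centred and independent of $X^\theta$, Lemma~\ref{lem:comparison}(3) shows that $a_\theta$ is superadditive. Moreover $|a_\theta(t)|\lesssim_\theta t$, by \eqref{eqn:mild} and Proposition~\ref{prop:roughness}. Thus
\[
\oH(\theta)=\lim_{t\to\infty}\frac{a_\theta(t)}t=\sup_{t>0}\frac{a_\theta(t)}t
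\]
exists. The map $\theta\mapsto a_\theta(t)$ is convex by Lemma~\ref{lem:comparison}(3), and $Lt$-Lipschitz by \eqref{eqn:secant}. So $\oH$ is convex and $L$-Lipschitz.

\begin{definition}\label{def:typical}
A slope $\theta$ is \emph{typical} if there are $v\in\RR$ and $\Lambda<\infty$ such that
\[
\oH(\theta+\eta)\le\oH(\theta)+v\eta+\Lambda\eta^2\qquad\text{for all }\eta\in\RR.
\]
\end{definition}

In this case $\oH$ is differentiable at $\theta$ and $v=\oH'(\theta)$. A convex function is twice differentiable almost everywhere, and $\oH$ is Lipschitz. Therefore \emph{almost every slope is typical}. The opposite bound holds at every slope, and even at finite times.

\begin{proposition}[Curvature]\label{prop:curvature}
For every compact interval there is $c>0$ such that $\theta\mapsto a_\theta(t)-ct\theta^2$ is convex on it, for all $t>0$.
\end{proposition}

\begin{proof}
Let $\delta,\eta\in(0,1]$, $u=u^\theta$, $X=X^\theta$ and $\tilde u_\pm=u^{\theta\pm\delta,\mp\eta}$. By \eqref{eqn:ito} and \eqref{eqn:bregman},
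\[
h^{\theta\pm\delta,\mp\eta}(t,0)-h^\theta(t,0)\ge\pm\delta\,\bE X_t\mp\eta\,\bE\int_0^tu(t-s,X_s)ds-\frac{\eta^2}2\bE\int_0^tG(\tilde u_\pm,u)(t-s,X_s)ds.
\]
By \eqref{eqn:shear}, $\tilde u_\pm(t-s,X_s)$ is the slope $u^{\theta\pm\delta}$ for a sheared noise, evaluated along the path $X_s\mp\eta(t-s)$. So Proposition~\ref{prop:paths} applies to both arguments of $G$, and the last integral has expectation at most $Ct$ for some $C\ge1$. Also by \eqref{eqn:shear},
\[
\EE h^{\theta\pm\delta,\mp\eta}(t,0)=a_{\theta\pm\delta}(t)\mp\eta\theta t-\eta\delta t.
\]
We take expectations and add the two inequalities. The terms of opposite sign cancel, and
\[
a_{\theta+\delta}(t)+a_{\theta-\delta}(t)-2a_\theta(t)\ge2\eta\delta t-C\eta^2t.
\]
For $\eta=\delta/C$ the right-hand side equals $\delta^2t/C$. Since $a_\theta(t)$ is continuous in $\theta$, the claim follows.
\end{proof}

\subsection{Upper Bounds}
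In Lemma~\ref{lem:variance} we bounded the height fluctuations by the wandering of the characteristic. We need two more inequalities. The first controls the effect of the initial condition, and with it the error $t\oH-a$.

\begin{lemma}\label{lem:sandwich}
Let $f(y)=\theta y+Y(y)$ be admissible, let $\delta>0$, and let $M_\delta$ be defined with base point $y_0$. Then
\[
|h^f(t,0)-h^\theta(t,0)-Y(y_0)|\le M_\delta+\delta\big(1+\bE(X_t^{\theta+\delta}-y_0)^++\bE(X_t^{\theta-\delta}-y_0)^-\big).
\]
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:comparison} repeatedly. For the lower bound,
\[
h^f(t,0)-h^\theta(t,0)\ge\bE Y(X^\theta_t)\ge Y(y_0)-M_\delta-\delta\,\bE|X^\theta_t-y_0|.
\]
For the upper bound set $g(y)=\theta y+\delta\sqrt{1+(y-y_0)^2}$. Then $f\le g+Y(y_0)+M_\delta$, and
\[
h^g(t,0)-h^\theta(t,0)\le\delta\big(1+\bE|X^g_t-y_0|\big).
\]
Since $|g'-\theta|\le\delta$, both $X^g$ and $X^\theta$ lie between $X^{\theta-\delta}$ and $X^{\theta+\delta}$.
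\end{proof}

The second inequality bounds the characteristic by a difference of two heights.

\begin{lemma}\label{lem:thermal}
For $t\ge1$ and $|\eta|\le1$, and locally uniformly in $\theta$,
\[
\Big\|\big(\eta X_t^\theta-h^{\theta+\eta}(t,0)+h^\theta(t,0)\big)^+\Big\|_p\lesssim t^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $q_s$, $\Psi_s$ and $G_s$ be the values of $u^{\theta+\eta}-u^\theta$, $\Psi(u^{\theta+\eta},u^\theta)$ and $G(u^{\theta+\eta},u^\theta)$ at $(t-s,X^\theta_s)$. By \eqref{eqn:ito} the quantity in the inner brackets equals $N_t-\int_0^t\Psi_sds$, where $N=\int q\,dB$. Put $\mu=t^{-1/4}$. Distinguishing whether $\mu G_s\le1$ or not, we get from \eqref{eqn:bregman} that $\Psi_s\ge\frac\mu2q_s^2(1-\mu^3G_s^3)$. Hence
\[
N_t-\int_0^t\Psi_sds\le\Big(N_t-\frac\mu2\langle N\rangle_t\Big)+\frac1{2t}\int_0^tq_s^2G_s^3\,ds.
\]
Since $\bE\exp(\mu N_t-\mu^2\langle N\rangle_t/2)\le1$, the positive part of the first term has $L^p$ norm $\lesssim\mu^{-1}$. The second term is bounded in $L^p$ by Jensen's inequality and Proposition~\ref{prop:paths}.
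\end{proof}

From now on we fix a typical slope $\theta$, we write $v=\oH'(\theta)$, and we let constants depend on $\theta$.

\begin{proposition}\label{prop:upper}
For all $t\ge1$, $p\ge1$ and $\theta'\in\RR$,
\[
\|X_t^{\theta'}-vt\|_p\lesssim t^{2/3}+t|\theta'-\theta|,\qquad\|h^\theta(t,0)-t\oH(\theta)\|_p\lesssim t^{1/3}.
\]
\end{proposition}

\begin{proof}
Fix $t$ and an even $p$. For $\eta>0$ define
\[
\LL(\eta)=1+\|(X_t^{\theta+\eta}-vt)^+\|_p+\|(X_t^{\theta-\eta}-vt)^-\|_p.
\]
This function is non-decreasing, and it bounds $\|X_t^{\theta'}-vt\|_p$ whenever $|\theta'-\theta|\le\eta$. Since the drift is bounded, $\LL(\eta)\lesssim t$.

\textit{Step 1.} We bound the height by $\LL$. Let $|\theta'-\theta|\le\eta$ and $0<\delta\le\eta$. We apply Lemma~\ref{lem:sandwich} with $y_0=vt$ to the right-hand side of \eqref{eqn:restart}, at the slope $\theta'$. By Proposition~\ref{prop:roughness} and Lemma~\ref{lem:chaining}, uniformly in $T$,
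\[
a_{\theta'}(T+t)-a_{\theta'}(T)\le a_{\theta'}(t)+C\delta^{-1}+\delta\LL(2\eta).
\]
Averaging over $T=0,t,2t,\dots$ gives $0\le t\oH(\theta')-a_{\theta'}(t)\le C\delta^{-1}+\delta\LL(2\eta)$. We choose $\delta=\eta\wedge\LL(2\eta)^{-1/2}$ and add the second bound in \eqref{eqn:height-by-wandering}. This yields
\begin{equation}\label{eqn:height-by-L}
\|h^{\theta'}(t,0)-t\oH(\theta')\|_p\lesssim\eta^{-1}+\LL(2\eta)^{1/2},\qquad|\theta'-\theta|\le\eta.
\end{equation}

\textit{Step 2.} We bound $\LL$ by the height. Let $t^{-1/3}\le\eta\le1$. By Lemma~\ref{lem:thermal}, up to an error of order $t^{1/4}$ in $L^p$,
\[
\pm\eta\,(X_t^{\theta\pm\eta}-vt)\le h^{\theta\pm2\eta}(t,0)-h^{\theta\pm\eta}(t,0)\mp\eta vt.
\]
Since $\oH$ is convex and $\theta$ is typical, $\oH(\theta\pm2\eta)-\oH(\theta\pm\eta)\mp\eta v\le4\Lambda\eta^2$. Together with \eqref{eqn:height-by-L} we obtain
\[
\LL(\eta)\lesssim1+\eta^{-1}\big(t^{1/4}+t\eta^2+\eta^{-1}+\LL(4\eta)^{1/2}\big)\lesssim t\eta+\eta^{-1}\LL(4\eta)^{1/2}.
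\]
For $\eta\ge1$ the same bound holds trivially.

\textit{Step 3.} Let $\LL_*=\sup_{\eta\ge t^{-1/3}}\LL(\eta)/(t\eta)$, which is finite. Since $t\eta^3\ge1$, the last display gives $\LL_*\lesssim1+\LL_*^{1/2}$. So $\LL_*\lesssim1$, which is the first claim. The second follows from \eqref{eqn:height-by-L} with $\eta=t^{-1/3}$.
\end{proof}

\subsection{Lower Bounds}
We abbreviate $a=a_\theta$. The idea is that by convexity a rough interface grows faster than a flat one, and that the curvature bound quantifies the gain.

\begin{proposition}\label{prop:deficit}
For all large $t$ we have $t\oH(\theta)-a(t)\gtrsim t^{1/3}$.
\end{proposition}

\begin{proof}
Let $\ell=At^{2/3}$, where $A\ge2$ will be chosen later. No constant in this proof depends on $A$. Let $\psi$ be a smooth, even probability density that is supported in $[-1,1]$, constant on $[-\hh,\hh]$ and non-increasing on $[0,\infty)$, and put $\psi_\ell=\ell^{-1}\psi(\cdot/\ell)$. With $Y$ as in \eqref{eqn:restart} we set
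\[
\overline Y=\psi_\ell*Y,\qquad\sigma=\overline Y'(vt).
\]
Both $\overline Y(vt)$ and $\sigma$ are centred. Subtracting the constant $Y(vt)$ before differentiating, we get from Lemma~\ref{lem:chaining} with $\delta=\ell^{-1/2}$ that
\begin{equation}\label{eqn:smoothed}
\|\sigma\|_p\lesssim\ell^{-1/2},\qquad|\overline Y''(y)|\le\zeta\,\ell^{-3/2}\big(1+|y-vt|/\ell\big)\ \text{ for all }y,\ \text{ with }\|\zeta\|_p\lesssim1.
\end{equation}

\textit{Step 1.} We show that $\EE\sigma^2\gtrsim\ell^{-1}$ for all $T$ larger than some $T_0(\ell)$. By stationarity $\sigma$ has the law of
\[
\int_{\ell/2}^\ell\big(Y(\rho)-Y(-\rho)\big)\,|\psi_\ell'(\rho)|\,d\rho,
\]
and the weight $|\psi_\ell'|$ has mass $\psi(0)/\ell$ on $[\ell/2,\ell]$. For $\ell/2\le\rho\le\rho'\le\ell$, Proposition~\ref{prop:ibp} at time $T$ gives
\[
\EE\big[(Y(\rho)-Y(-\rho))(Y(\rho')-Y(-\rho'))\big]=\int_{-\rho}^\rho\EE\big[K(x,\rho')+K(-\rho',x)\big]dx\ge\int_{-\rho}^0\EE K(x,\rho')\,dx.
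\]
In the last integral $1\le\rho'-x\le2\ell$. By Lemmata~\ref{lem:kernel} and~\ref{lem:coalescence} it is $\gtrsim\ell$ for large $T$, and the claim follows.

\textit{Step 2.} By stationarity we may replace $Y$ by $Y(\cdot+z)$ in \eqref{eqn:restart}. Conditionally on $Y$, we use Lemma~\ref{lem:comparison}(3) to compare this initial condition with the linear one of slope $\theta+\sigma$. Then we average over $z$ with the weight $\psi_\ell$. Writing $X=X^{\theta+\sigma}$, we get
\[
a(T+t)-a(T)\ge\EE\,a_{\theta+\sigma}(t)+\EE\big[\overline Y(X_t)-\sigma X_t\big].
\]
Let $d$ be a subgradient of $\theta'\mapsto a_{\theta'}(t)$ at $\theta$. By convexity and Proposition~\ref{prop:curvature},
\[
a_{\theta+\sigma}(t)\ge a(t)+d\sigma+ct\sigma^2\one_{|\sigma|\le1}\ge a(t)+d\sigma+ct(\sigma^2-\sigma^4).
\]
So the first expectation is at least $a(t)+c't/\ell-Ct/\ell^2$.

In the second we expand $\overline Y$ around $vt$. The terms of order zero and one give $\EE[\overline Y(vt)-\sigma vt]=0$. Proposition~\ref{prop:upper}, applied conditionally on $Y$, shows that $\|X_t-vt\|_p\lesssim t^{2/3}+t\|\sigma\|_p\lesssim t^{2/3}$. By \eqref{eqn:smoothed} the remainder is thus $\lesssim\ell^{-3/2}t^{4/3}$ in $L^1$. Altogether, for $T\ge T_0(\ell)$,
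\[
a(T+t)-a(T)-a(t)\ge\big(c'A^{-1}-CA^{-3/2}\big)t^{1/3}-Ct^{-1/3}.
\]
We fix $A$ so large that the bracket is positive, and we average over $T\in t\NN$.
\end{proof}

If the variance were small, the interface would be almost flat at time $t$, and $a$ would be almost additive. This is incompatible with what we have just shown.

\begin{proposition}\label{prop:variance-lower}
For all large $t$ we have $\Var h^\theta(t,0)\gtrsim t^{2/3}$.
\end{proposition}

\begin{proof}
Suppose that $t^{-2/3}\Var h^\theta(t,0)\to0$ along a sequence $t\to\infty$. All limits below are taken along it. The stationary processes $t^{-1/3}Y^\theta_t(t^{2/3}\,\cdot)$ are uniformly diffusive, and they tend to zero in $L^2$ at every point. By Kolmogorov's criterion their suprema over compact sets tend to zero in $L^1$. Together with the second claim of Lemma~\ref{lem:chaining} this shows that, for $Y=Y^\theta_t$ and any base point,
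\[
\EE M_\delta=o(t^{1/3})\qquad\text{if }\delta=\kappa t^{-1/3}\text{ with }\kappa>0\text{ fixed}.
\]
Fix $n\in\NN$ and $\kappa\le n^{-1/3}$. We restart the equation at time $t$ and run it for a time $nt$. By Lemma~\ref{lem:sandwich} with $y_0=vnt$ and Proposition~\ref{prop:upper},
\[
a((n+1)t)-a(t)-a(nt)\le\EE M_\delta+C\delta(nt)^{2/3}=\big(o(1)+C\kappa n^{2/3}\big)t^{1/3}.
\]
Since $\kappa$ is arbitrary, induction gives $a(nt)\le na(t)+o(t^{1/3})$ for every $n$. Now Propositions~\ref{prop:deficit} and~\ref{prop:upper} imply
\[
cnt^{1/3}\le n\big(t\oH(\theta)-a(t)\big)\le nt\oH(\theta)-a(nt)+o(t^{1/3})\le C(nt)^{1/3}+o(t^{1/3}).
\]
For large $n$ this is a contradiction.
\end{proof}

\subsection{The Main Result}
We are now in a position to put the estimates together.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{assu:main} let $\theta$ be a typical slope, as is the case for Lebesgue-almost every $\theta\in\RR$, and let $v=\oH'(\theta)$. There is $t_0<\infty$ such that the following holds for all $t\ge t_0$ and $p\ge1$.
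\begin{enumerate}
\item The height satisfies
\[
\Var h^\theta(t,0)\asymp t^{2/3},\qquad t\oH(\theta)-\EE h^\theta(t,0)\asymp t^{1/3},\qquad\|h^\theta(t,0)-t\oH(\theta)\|_p\asymp t^{1/3}.
\]
\item The characteristic from $(t,0)$ satisfies
\[
t^{2/3}\lesssim\inf_{y\in\RR}\EE|X^\theta_t-y|\le\|X^\theta_t-vt\|_p\lesssim t^{2/3}.
\]
\item For all $|x|\ge2$,
\[
\Var\big(h^\theta(t,x)-h^\theta(t,0)\big)\asymp|x|\wedge t^{2/3}.
\]
\item Let $f(y)=\theta y+Y(y)$, where $Y$ is diffusive, almost surely admissible and independent of $\xi$. Then for all $x\in\RR$, and in fact for all $t\ge1$,
\[
\|h^f(t,x)-\theta x-t\oH(\theta)-Y(x+vt)\|_p\lesssim t^{1/3}.
\]
\end{enumerate}
The constants depend only on $H,\varphi,\theta,p$ and, in the last point, on the diffusivity constants of $Y$.
\end{theorem}

\begin{proof}
The first point combines Propositions~\ref{prop:upper}, \ref{prop:deficit} and~\ref{prop:variance-lower}. The second follows from Proposition~\ref{prop:upper} and from the first bound in \eqref{eqn:height-by-wandering}. For the fourth we may translate to $x=0$. Then we apply Lemma~\ref{lem:sandwich} with $y_0=vt$ and $\delta=t^{-1/3}$, followed by Lemma~\ref{lem:chaining} and Proposition~\ref{prop:upper}.

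The upper bound in the third point follows from \eqref{eqn:variance}, since $k\lesssim1$ and $\int_0^\infty k\lesssim t^{2/3}$. For the lower bound it suffices to find $\kappa>0$ such that $k(y)\gtrsim1$ for $1\le y\le\kappa t^{2/3}$.

Let $q(y)=\PP(\tau\le t)$ for characteristics from $0$ and $y$ that are driven by independent Brownian motions. Moving $y$ to the right can only delay the meeting, so $q$ is non-increasing. Let $Z$ be the difference of the two paths and fix $d>0$. The event that $\tau>t-1$ and $Z_{t-1}\le d$ has probability at most $q(y)/\pi(d)$. If $Z_{t-1}>d$, then $Z_t<r$ has conditional probability at most $\epsilon(d)=\bP(\sqrt2B_1<r+2L-d)$. By \eqref{eqn:K-upper} we deduce that
\[
k(y)\lesssim q(y)/\pi(d)+\epsilon(d).
\]
Moreover $k(y)\lesssim1\wedge(t^{2/3}/y)^2$, by \eqref{eqn:K-tail} and Proposition~\ref{prop:upper}. Splitting the integral of $k$ at $\kappa t^{2/3}$ and at $At^{2/3}$, we find
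\[
1\lesssim t^{-2/3}\int_0^\infty k(y)\,dy\lesssim\kappa+A^{-1}+A\epsilon(d)+A\,\frac{q(\kappa t^{2/3})}{\pi(d)}.
\]
We choose $\kappa$ small, $A$ large and then $d$ large, and conclude that $q(\kappa t^{2/3})\gtrsim1$. Since $k(y)\gtrsim q(y)$ for $y\ge1$ by Lemma~\ref{lem:kernel}, the proof is complete.
\end{proof}

Let us write $\bar h(t,x)=h^\theta(t,x-vt)-\theta(x-vt)-t\oH(\theta)$ for the height in the moving frame, and
\[
\mathfrak h_\ve(t,x)=\ve^{1/2}\,\bar h(\ve^{-3/2}t,\ve^{-1}x).
\]

\begin{corollary}\label{cor:tight}
For typical $\theta$ the family $(\mathfrak h_\ve)_{\ve\le1}$ is tight in $C(\RR_{\ge0}\times\RR)$. Every limit point $\mathfrak h$ as $\ve\to0$ is locally $(1/3-)$-H\"older continuous in time and $(1/2-)$-H\"older continuous in space, and for all $t>0$ and $x\in\RR$
\[
\Var\mathfrak h(t,x)\asymp t^{2/3},\qquad-\EE\mathfrak h(t,x)\asymp t^{1/3},\qquad\Var\big(\mathfrak h(t,x)-\mathfrak h(t,0)\big)\asymp|x|\wedge t^{2/3}.
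\]
\end{corollary}

\begin{proof}
We claim that $\|\bar h(T+s,x)-\bar h(T,x)\|_p\lesssim s^{1/3}$ for all $T,s\ge0$. For $s\ge1$ this is Theorem~\ref{thm:main}(4) for the equation restarted at time $T$. For $s\le1$ the mild formulation and Proposition~\ref{prop:roughness} give the better bound $\sqrt s$. Since $Y_t^\theta$ is uniformly diffusive, we obtain
\[
\|\mathfrak h_\ve(t,x)-\mathfrak h_\ve(t',x')\|_p\lesssim|t-t'|^{1/3}+|x-x'|^{1/2},
\]
and $\mathfrak h_\ve(0,\cdot)=0$. Tightness and regularity follow from Kolmogorov's criterion. The remaining claims follow from Theorem~\ref{thm:main} by uniform integrability.
\end{proof}

\section{Slopes Along Lipschitz Paths}\label{sec:paths}

It remains to prove Proposition~\ref{prop:paths}. At a fixed point the slope has bounded moments, but the path may seek out the rare places where it is large. A union bound over all paths would cost a power of $\log t$. To avoid this loss we show that an interface which is regular on a large scale becomes regular on a smaller scale, with a high probability \emph{conditionally on the past}. Then a counting argument applies on each scale.

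Throughout this section $\theta$ ranges in a compact set, and we put
\[
\kappa=\frac1{4(m+2)},\qquad\ell_T=T^{3/4},\qquad e_{T,y}(z)=e^{|z-y|/T}.
\]

\subsection{One Step}

\begin{definition}
Let $T\ge1$. An admissible function $f$ is \emph{$T$-regular at $y$} if for all $z\in\RR$
\[
|f'(z)-\theta|\le T^\kappa e_{T,y}(z),\qquad|f(z+\ell_T)-f(z)-\theta\ell_T|\le\ell_TT^{-\kappa}e_{T,y}(z).
\]
\end{definition}

We will pass from pointwise bounds to local suprema through the elementary inequality
\begin{equation}\label{eqn:sobolev}
\sup_{[n,n+1]}|F|^p\le\int_n^{n+1}\big(|F|^p+p|F|^{p-1}|F'|\big)\,dz.
\end{equation}

\begin{lemma}\label{lem:contraction}
Let $f$ be deterministic and $T$-regular at $y$, and write $e=e_{T,y}$. Then the field $\bar u$ from \eqref{eqn:case2} satisfies, for all $x$ and $p$,
\[
\|\bar u(T,x)-\theta\|_p\lesssim T^{-\kappa}e(x)^m.
\]
Moreover $\|\partial_xu^f(T,x)\|_p\lesssim T^\kappa e(x)$.
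\end{lemma}

\begin{proof}
Write $h=h^f$, $u=u^f$, $h^\lambda=h^{f,\lambda}$ and $u^\lambda=u^{f,\lambda}$. We will use repeatedly that a diffusion $X$ with drift bounded by $L$ satisfies
\begin{equation}\label{eqn:exp-moment}
\bE\,e^{k|X_s-X_0|/T}\lesssim_k1,\qquad s\le T,\ k>0.
\end{equation}

\textit{Step 1.} We start with crude bounds. Proposition~\ref{prop:roughness} in the case \eqref{eqn:case1} and \eqref{eqn:exp-moment} give $\|u(s,z)-\theta\|_p\lesssim T^\kappa e(z)$ for $s\le T$. By Lemma~\ref{lem:gradient} we have $\|\partial_xu(s,z)\|_p\lesssim(1+s^{-1/2})T^\kappa e(z)$, which contains the last claim. By \eqref{eqn:shear} the same bounds hold for $u^\lambda$ with $|\lambda|\le1$. Hence \eqref{eqn:sobolev} yields
\[
\EE\sup_{[n,n+1]}|u^\lambda(s,\cdot)|^{2p}\lesssim(1+s^{-1/2})\,T^{2\kappa p}e(n)^{2p}.
\]
Let $X$ be the characteristic of $h$ from $(T,x)$. By \eqref{eqn:exp-moment}, $\PP(X_s\in[n,n+1])\lesssim e^{-2(p+1)|n-x|/T}$. We apply the Cauchy--Schwarz inequality on each unit interval and sum over $n\in\ZZ$, which gives
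\[
\EE|u^\lambda(T-s,X_s)|^p\lesssim\big(1+(T-s)^{-1/2}\big)\,T^{1+\kappa p}e(x)^p.
\]
We use this with $mp$ in place of $p$, where $p\ge1/\kappa$. By Jensen's inequality,
\begin{equation}\label{eqn:G-crude}
\Big\|\frac1T\,\bE\int_0^TG(u^\lambda,u)(T-s,X_s)\,ds\Big\|_p\lesssim T^{(m+1)\kappa}e(x)^m.
\end{equation}
The bound for smaller $p$ follows.

\textit{Step 2.} Let $\lambda=\pm T^{-1/4}$, so that $\lambda T=\pm\ell_T$. By \eqref{eqn:ito} and \eqref{eqn:bregman} with $g=f$,
\[
\pm\big(\bar u(T,x)-\theta\big)\le\frac{h^\lambda(T,x)-h(T,x)\mp\theta\ell_T}{\ell_T}+\frac{|\lambda|}{2T}\,\bE\int_0^TG(u^\lambda,u)(T-s,X_s)\,ds.
\]
Two applications of \eqref{eqn:shear} show that $\EE h^\lambda(T,x)=\EE h(T,x\pm\ell_T)=\EE h^{f(\cdot\pm\ell_T)}(T,x)$. By \eqref{eqn:secant} and the regularity of $f$,
\[
\big|\EE[h^\lambda(T,x)-h(T,x)]\mp\theta\ell_T\big|\le\EE\big|f(\widehat X_T\pm\ell_T)-f(\widehat X_T)\mp\theta\ell_T\big|\lesssim\ell_TT^{-\kappa}e(x).
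\]
By Lemma~\ref{lem:malliavin} both heights are within $O(\sqrt T)$ of their means in $L^p$. With \eqref{eqn:G-crude} we arrive at
\[
\|\bar u(T,x)-\theta\|_p\lesssim\big(T^{-\kappa}+T^{-1/4}+T^{-1/4+(m+1)\kappa}\big)e(x)^m.
\]
By the choice of $\kappa$ the bracket is at most $3T^{-\kappa}$.
\end{proof}

\begin{lemma}\label{lem:one-step}
There is $S_0$ such that the following holds for all $S\ge S_0$ and $q\ge1$, with $T=S^2$. Let $I$ be an interval of length $2(L+3)T$, and let $f$ be deterministic and $T$-regular at some point of $I$. Then
\[
\PP\big(h^f(T,\cdot)\text{ is $S$-regular at every point of }I\big)\ge1-C_qS^{-q}.
\]
The same bound holds for $h^\theta(s,\cdot)$ in place of $h^f(T,\cdot)$, for every $s\ge0$.
\end{lemma}

\begin{proof}
Let $g=h^f(T,\cdot)$, $d(z)=\operatorname{dist}(z,I)$ and $Q(z)=g(z+\ell_S)-g(z)-\theta\ell_S$. We combine Lemma~\ref{lem:contraction} with Proposition~\ref{prop:roughness} in the case \eqref{eqn:case2}. Since $\ell_S^{-1/2}\le S^{-2\kappa}=T^{-\kappa}$, this gives
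\[
\|g'(z)-\theta\|_p\lesssim e^{md(z)/T},\qquad\|g''(z)\|_p\lesssim T^\kappa e^{md(z)/T},\qquad\|Q(z)\|_p\lesssim\ell_SS^{-2\kappa}e^{md(z)/T}.
\]
These three bounds also hold for $g=h^\theta(s,\cdot)$, by Proposition~\ref{prop:roughness} and Lemma~\ref{lem:gradient}. They are all that we use below.

Consider the event that for all $n\in\ZZ$
\[
\sup_{[n,n+1]}|g'-\theta|\le S^{\kappa/2}e^{d(n)/S},\qquad|Q(n)|\le\ell_SS^{-3\kappa/2}e^{d(n)/S}.
\]
Let $S\ge2m$. By \eqref{eqn:sobolev} and Markov's inequality, the probability of its complement is at most
\[
C_p\,T^\kappa S^{-\kappa p/2}\sum_{n\in\ZZ}e^{-pd(n)/(2S)}\lesssim T^{1+\kappa}S^{-\kappa p/2}.
\]
For large $p$ this is $\lesssim S^{-q}$.

On the event itself we use that $Q'(z)=g'(z+\ell_S)-g'(z)$ and $\ell_S\le S$. We find that for all $z\in\RR$
\[
|g'(z)-\theta|\le CS^{\kappa/2}e^{d(z)/S},\qquad|Q(z)|\le C\big(\ell_SS^{-3\kappa/2}+S^{\kappa/2}\big)e^{d(z)/S},
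\]
with an absolute constant $C$. Since $e^{d(z)/S}\le e_{S,y}(z)$ for every $y\in I$, this implies $S$-regularity at all points of $I$ once $S$ is large.
\end{proof}

\subsection{Counting Irregular Times}
The next argument is a directed version of the usual bound for greedy lattice animals \cite{CGGK93}.

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Write $h=h^\theta$. We call a time $s\in[0,t]$ \emph{$S$-bad} if $h(t-s,\cdot)$ is not $S$-regular at $\gamma_s$. Let $\beta(S)$ be the expected Lebesgue measure of the set of $S$-bad times. We will show that for $S\ge S_0$ and every $q$
\begin{equation}\label{eqn:recursion}
\beta(S)\le\one_{S^2\le t}\,\beta(S^2)+C_q\,tS^{-q}.
\end{equation}
Iterating this gives $\beta(S)\lesssim_qtS^{-q}$. If $|u^\theta(t-s,\gamma_s)-\theta|>S^\kappa$, then $s$ is $S$-bad. So the proposition follows by integrating over $S$.

\textit{Step 1.} Let $T=S^2$ and $\rho\in[0,T\wedge t)$, and let $s_i=\rho+iT$ for $0\le i<N$ be the points of this form in $[0,t]$. We condition on $B$, which does not affect the noise. For $n\in\ZZ$ let $I_{i,n}$ be the interval with centre $\gamma_0+B_{s_i}+nT$ and length $2(L+3)T$. Let $E_{i,n}$ be the event that both of the following hold:
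\begin{itemize}
\item $h(t-s_i,\cdot)$ fails to be $S$-regular at some point of $I_{i,n}$;
\item either $i=N-1$, or $h(t-s_{i+1},\cdot)$ is $T$-regular at some point of $I_{i,n}$.
\end{itemize}
This event depends only on the noise up to time $t-s_i$. Put $\varrho=C_{2q}S^{-2q}$. For $i<N-1$, Lemma~\ref{lem:one-step} shows that $E_{i,n}$ has conditional probability at most $\varrho$, given the noise up to time $t-s_{i+1}$. For $i=N-1$ the same bound holds without conditioning, by the last claim of that lemma. Therefore any $k$ of these events with distinct first indices occur simultaneously with probability at most $\varrho^k$.

\textit{Step 2.} Let $n_i=\lfloor(\gamma_{s_i}-\gamma_0-B_{s_i})/T\rfloor$ and $n_{-1}=0$. Then $|n_i-n_{i-1}|\le L+2$. Let $J$ be the number of $i$ for which $E_{i,n_i}$ occurs. There are at most $(eN/k)^k$ ways to choose indices $i_1<\dots<i_k$. Given these, and with $i_0=-1$, the number of possible values of $(n_{i_1},\dots,n_{i_k})$ is at most
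\[
\prod_{l=1}^k3(L+2)(i_l-i_{l-1})\le\big(3(L+2)N/k\big)^k,
\]
by the inequality of arithmetic and geometric means. Hence $\PP(J\ge k)\le(k_0/k)^{2k}$ with $k_0=CN\sqrt\varrho$. Summing over $k$, separately for $k_0\ge\hh$ and for $k_0<\hh$, we obtain $\EE J\lesssim k_0\lesssim NS^{-q}$.

\textit{Step 3.} We always have $\gamma_{s_i}\in I_{i,n_i}$. If $i<N-1$ and $|B_{s_{i+1}}-B_{s_i}|\le T$, then also $\gamma_{s_{i+1}}\in I_{i,n_i}$. So if $s_i$ is $S$-bad and $E_{i,n_i}$ does not occur, then $i<N-1$, and either $|B_{s_{i+1}}-B_{s_i}|>T$ or $s_{i+1}$ is $T$-bad. It follows that
\[
\EE\,\#\{i:s_i\text{ is $S$-bad}\}\le\EE\,\#\{i\ge1:s_i\text{ is $T$-bad}\}+C_qNS^{-q}+2Ne^{-T/2}.
\]
The first term on the right vanishes if $T>t$. We integrate over $\rho$ and use that $N(T\wedge t)\le2t$. This proves \eqref{eqn:recursion}.
\end{proof}

\appendix

\section{Orthogonal Flows on Wiener Space}

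The following is the standard formula for the generator of a second quantised group. We include the short proof. Let $(U_z)_{z\in\RR}$ be a strongly continuous group of orthogonal maps of the $L^2$ space over which $W$ is defined, with generator $A$. For $F\in L^2(\PP)$ let $F^z$ be obtained from $F$ by replacing $W(k)$ with $W(U_zk)$.

\begin{lemma}\label{lem:rotation}
Let $F,\Phi\in\mathbb D^{1,2}$. Suppose that $DF$ lies in the domain of $A$ almost surely, with $\EE\|ADF\|^2<\infty$. Then
\[
\frac d{dz}\Big|_{z=0}\EE[F^z\Phi]=\EE\langle ADF,D\Phi\rangle.
\]
\end{lemma}

\begin{proof}
Let $f_n$ and $g_n$ be the symmetric kernels in the chaos expansions of $F$ and $\Phi$, so that $\EE[F^z\Phi]=\sum_nn!\langle U_z^{\otimes n}f_n,g_n\rangle$. Let $A_1$ denote $A$ acting on the first variable. By assumption, $\sum_nn\,n!\|A_1f_n\|^2$ and $\sum_nn\,n!\|g_n\|^2$ are finite. By symmetry the $n$-th term has derivative $n\,n!\langle A_1f_n,g_n\rangle$ at zero, and its difference quotients are bounded by $n\,n!\|A_1f_n\|\|g_n\|$. So we may differentiate term by term, and the resulting series equals $\EE\langle ADF,D\Phi\rangle$.
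\end{proof}

\section{A Gradient Estimate}

\begin{lemma}\label{lem:gradient}
Let $w\ge1$ be a function such that $\log w$ is $1$-Lipschitz, and let $p\ge1$. Suppose that $\|u^f(s,z)-\theta\|_p\le C_1w(z)$ for all $s\le T$ and $z\in\RR$. Then
\[
\|\partial_xu^f(s,z)\|_p\le C_2\,(1+s^{-1/2})\,w(z),\qquad0<s\le T,
\]
where $C_2$ depends only on $C_1,p,L$ and $\varphi$. If $f(x)=\theta x$, the term $s^{-1/2}$ can be dropped.
\end{lemma}

\begin{proof}
Write $u=u^f$ and $s_0=(s-1)^+$. For $s'\in(s_0,s]$ we have
\[
u(s')-\theta=P_{s'-s_0}(u(s_0)-\theta)+\int_{s_0}^{s'}\partial_xP_{s'-\rho}\,\xi(d\rho)+\int_{s_0}^{s'}\partial_xP_{s'-\rho}H(u(\rho))\,d\rho.
\]
Let $\nabla_\ve$ be the spatial difference quotient with step $\ve\in(0,1]$, and let $n(s')=\sup_z\|\nabla_\ve u(s',z)\|_p/w(z)$. This is bounded on $[s_0,s]$ for fixed $\ve$. For $\rho\le1$ the operator $\partial_xP_\rho$ has norm $\lesssim\rho^{-1/2}$ with respect to the weighted norm in the definition of $n$. The spatial derivative of the stochastic integral is Gaussian with bounded variance, and $|\nabla_\ve H(u)|\le L|\nabla_\ve u|$. Hence, uniformly in $\ve$,
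\[
n(s')\lesssim(s'-s_0)^{-1/2}+1+\int_{s_0}^{s'}(s'-\rho)^{-1/2}n(\rho)\,d\rho.
\]
The singular Gronwall inequality gives $n(s)\lesssim(s-s_0)^{-1/2}$, and we let $\ve\to0$. If $f(x)=\theta x$ and $s_0=0$, then the first term on the right is absent and we obtain $n(s)\lesssim1$.
\end{proof}

\begin{thebibliography}{CGGK93}

\bibitem[ACQ11]{ACQ11} G.~Amir, I.~Corwin, and J.~Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.}, 64, 2011.

\bibitem[BCK14]{BCK14} Y.~Bakhtin, E.~Cator, and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.}, 27, 2014.

\bibitem[BD23]{BD23} Y.~Bakhtin and D.~Dow. Differentiability of the effective Lagrangian for Hamilton-Jacobi-Bellman equations in dynamic random environments. arXiv:2305.17276, 2023.

\bibitem[BK18]{BK18} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity}, 31, 2018.

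\bibitem[BKS12]{BKS12} M.~Bal\'azs, J.~Komj\'athy, and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 48, 2012.

\bibitem[Bog98]{Bog98} V.~I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.

\bibitem[BQS11]{BQS11} M.~Bal\'azs, J.~Quastel, and T.~Sepp\"al\"ainen. Fluctuation exponent of the KPZ/stochastic Burgers equation. \emph{J. Amer. Math. Soc.}, 24, 2011.

\bibitem[BS10]{BS10} M.~Bal\'azs and T.~Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.}, 171, 2010.

\bibitem[CG06]{CG06} E.~Cator and P.~Groeneboom. Second class particles and cube root asymptotics for Hammersley's process. \emph{Ann. Probab.}, 34, 2006.

\bibitem[CGGK93]{CGGK93} J.~T. Cox, A.~Gandolfi, P.~S. Griffin, and H.~Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.}, 3, 1993.

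\bibitem[Cha23]{Cha23} S.~Chatterjee. Superconcentration in surface growth. \emph{Random Structures Algorithms}, 62, 2023.

\bibitem[DDG$^+$23]{DDG+23} T.~D. Drivas, A.~Dunlap, C.~Graham, J.~La, and L.~Ryzhik. Invariant measures for stochastic conservation laws on the line. \emph{Nonlinearity}, 36, 2023.

\bibitem[FV85]{FV85} F.~Family and T.~Vicsek. Scaling of the active zone in the Eden process on percolation networks and the ballistic deposition model. \emph{J. Phys. A}, 18, 1985.

\bibitem[GL26]{GL26} P.~Gao and L.~Li. Polynomial mixing for stochastic viscous conservation law equation on the whole line. arXiv:2608.29824, 2026.

\bibitem[GP17]{GP17} M.~Gubinelli and N.~Perkowski. KPZ reloaded. \emph{Comm. Math. Phys.}, 349, 2017.

\bibitem[GQ24]{GQ24} Y.~Gu and J.~Quastel. Integration by parts and invariant measure for KPZ. arXiv:2409.08465, 2024.

\bibitem[GQX26]{GQX26} Y.~Gu, J.~Quastel, and T.~Xian. Height function covariance and point-to-line coalescence in the directed landscape. arXiv:2611.33444, 2026.

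\bibitem[HQ18]{HQ18} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi}, 6, 2018.

\bibitem[HX19]{HX19} M.~Hairer and W.~Xu. Large scale limit of interface fluctuation models. \emph{Ann. Probab.}, 47, 2019.

\bibitem[KPZ86]{KPZ86} M.~Kardar, G.~Parisi, and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.}, 56, 1986.

\bibitem[LNS23]{LNS23} B.~Landon, C.~Noack, and P.~Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. \emph{Ann. Probab.}, 51, 2023.

\bibitem[MN12]{MN12} I.~Matic and J.~Nolen. A sublinear variance bound for solutions of a random Hamilton--Jacobi equation. \emph{J. Stat. Phys.}, 149, 2012.

\bibitem[MQR21]{MQR21} K.~Matetski, J.~Quastel, and D.~Remenik. The KPZ fixed point. \emph{Acta Math.}, 227, 2021.

\bibitem[Nua06]{Nua06} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}. Springer, second edition, 2006.

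\bibitem[NV09]{NV09} I.~Nourdin and F.~G. Viens. Density formula and concentration inequalities with Malliavin calculus. \emph{Electron. J. Probab.}, 14, 2009.

\bibitem[PR19]{PR19} N.~Perkowski and T.~C. Rosati. The KPZ equation on the real line. \emph{Electron. J. Probab.}, 24, 2019. arXiv:1808.00354.

\bibitem[QS23]{QS23} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.}, 36, 2023.

\bibitem[Vir20]{Vir20} B.~Vir\'ag. The heat and the landscape I. arXiv:2008.07241, 2020.

\bibitem[Yan25]{Yan25} K.~Yang. KPZ equation from a class of nonlinear SPDEs in infinite volume. arXiv:2507.10545, 2025.

\bibitem[ZZZ22]{ZZZ22} X.~Zhang, R.~Zhu, and X.~Zhu. Singular HJB equations with applications to KPZ on the real line. \emph{Probab. Theory Related Fields}, 183, 2022.

\end{thebibliography}

\end{document}
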